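\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
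\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title[Energy-critical SNLS on $\T^3$ below the energy space]{Global well-posedness of the energy-critical stochastic nonlinear Schr\"odinger equation on the three-dimensional torus below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing quintic nonlinear Schr\"odinger equation on $\T^3$ with an additive noise. Global solutions were known for noise with values in $H^1$. We prove global well-posedness for a class of noises that are rougher by a positive power, so that the solution has infinite energy. The initial data may contain a Gaussian part of the same roughness. In particular, the unforced equation is almost surely globally well-posed for Gaussian data below the energy space. The main step bounds the energy exchanged between the Gaussian part of the solution and the remainder, without using any Strichartz norm of the latter.
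\end{abstract}
\maketitle

\section{Introduction}
\subsection{Stochastic nonlinear Schr\"odinger equation}
This paper concerns the defocusing stochastic nonlinear Schr\"odinger equation (SNLS)
\begin{equation}\label{SNLS}
\begin{cases} i\partial_tu+\Delta u=|u|^4u+\phi\xi\\ u|_{t=0}=u_0+z_0,\end{cases}
\qquad (t,x)\in\R_+\times\T^3 .
\end{equation}
Here $\xi$ is a space-time white noise, $\phi$ is a bounded operator on $L^2(\T^3)$, $u_0\in H^1(\T^3)$ is deterministic, and $z_0$ is a Gaussian Fourier series, possibly zero.

On $\R^3$, the scaling symmetry of the deterministic equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^4u
\end{equation}
preserves the energy $\frac12\|\nabla u\|_2^2+\frac16\|u\|_6^6$. Thus $H^1$ is the critical space. Global well-posedness at this regularity was proved on $\R^3$ in \cite{CKSTT08}. On $\T^3$ it is due to Herr, Tataru and Tzvetkov \cite{HTT} for small data and to Ionescu and Pausader \cite{IP} in general. See \cite{Kwak} for higher-dimensional tori.

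The forced problem was treated in \cite{OO} on $\R^d$, and in \cite{CM} on tori at subcritical regularities. The closest result to ours is that of Li, Okamoto and Tao \cite{LOT}, who proved global well-posedness of \eqref{SNLS} when $z_0=0$ and $\phi\in\HS(L^2;H^1)$. Liu and Xu \cite{LX} recently treated $H^3$-valued L\'evy noises. Both proofs rest on the finiteness of the energy.

Below $H^1$, Nahmod and Staffilani \cite{NS} solved \eqref{NLS} on $\T^3$ with Gaussian data, almost surely for a short time and with positive probability for a prescribed time. The local theory was extended to other periodic models in \cite{Yue,Luo}; see \cite{OPW} for rough noise on $\R^d$. Almost sure global results below the energy space are known for the energy-critical Schr\"odinger equation on $\R^4$ \cite{DLM,KMV}, where Euclidean dispersion is essential. They are also known for energy-critical wave equations \cite{OP,BLL}, where the energy of the remainder obeys a Gronwall inequality. We are not aware of such a result for \eqref{SNLS} or \eqref{NLS} on $\T^3$.

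\subsection{Main result}
Write $S(t)=e^{it\Delta}$, $\NN(u)=|u|^4u$ and $e_n=(2\pi)^{-3/2}e^{in\cdot x}$. Let $\xi=\partial_tW$ with $W=\sum_nW_ne_n$, where the $W_n$ are independent complex Brownian motions for a given filtration. Let $z_0=\sum_na_ng_ne_n$, where the $g_n$ are independent standard complex Gaussians, measurable at time $0$. By a solution of \eqref{SNLS} we mean an adapted process satisfying
\begin{equation}\label{mild}
u(t)=S(t)(u_0+z_0)-i\int_0^tS(t-t')\NN(u)(t')\,dt'-i\int_0^tS(t-t')\phi\,dW(t').
\end{equation}
We assume one of the following.
\begin{itemize}
\item[(H1)] $\phi e_n=\phi_ne_n$, and for some $C_0>0$ and $c_n\ge0$ with $\sum\jb n^2c_n^2<\infty$,
\[
|\phi_n|\le c_n+C_0\jb n^{-\frac52+\eps},\qquad |a_n|\le C_0\jb n^{-\frac52+\eps}.
\]
\item[(H2)] $\phi\in\HS(L^2;H^1)$ and $z_0=0$.
\end{itemize}
The spaces $Y^0$ and $Z$ below are defined in Subsection \ref{SS:spaces}.

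\begin{theorem}\label{THM}
There is an absolute constant $\eps>0$ with the following property. Assume \textup{(H1)} or \textup{(H2)}, and let $u_0\in H^1(\T^3)$. Then \eqref{SNLS} has a global solution which almost surely belongs to $Y^0([0,T])\cap Z([0,T])$ for every $T>0$. It is pathwise unique in this class. Moreover:

\textup{(i)} Let $s<1-\eps$, or let $s=1$ in case \textup{(H2)}. Then $u\in C(\R_+;H^s)$ almost surely. If $u_0^j\to u_0$ in $H^1$, the corresponding solutions converge in probability in $C([0,T];H^s)$.

\textup{(ii)} With $\theta(t)=3\int_0^t\fint_{\T^3}|u|^4\,dx\,dt'$, we have almost surely
\[
e^{i\theta(t)}u(t)-S(t)z_0+i\int_0^tS(t-t')\phi\,e^{i\theta(t')}dW(t')\in C(\R_+;H^1).
\]
\end{theorem}

Case (H2) recovers the global solutions of \cite{LOT}; our uniqueness class contains the one used there. The new case is (H1). For instance, $\phi=\jb\nabla^{-5/2+\eps}$ is allowed. Then (ii) shows that, for each $t>0$, almost surely $u(t)\notin H^{1-\eps}$. Taking $\phi=0$ and using time reversal, we obtain global solutions for the random data of \cite{NS} in a range of regularities.

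\begin{corollary}
Let $0\le\alpha\le\eps$ and $u_0\in H^1(\T^3)$. Then \eqref{NLS} with data $u_0+\sum_n\jb n^{-5/2+\alpha}g_ne_n$ almost surely has a solution on $\R\times\T^3$, unique in the class above.
\end{corollary}

We now outline the proof. After the gauge transform of \cite{NS}, we write $u=y+z$, where $z$ is the rough Gaussian part. By perturbation from \cite{IP}, as in \cite{BOP,OO,LOT}, it is enough to bound $\|y\|_{H^1}$. Subtracting the divergent Gaussian contribution from the mass plus energy (compare \cite{OT}) leaves
\[
\tfrac12\|y\|_{H^1}^2+\tfrac16\|u\|_6^6+\Re\jb{y,z}_{H^1}.
\]
It\^o's formula controls this quantity, but the last term has no sign. At frequency $N$, H\"older's inequality bounds its time derivative only by about $N^{1/2}$. Strichartz norms of $y$ do not help, because no usable bound for them in terms of the energy is available.

Instead we count dimensions. We show that $P_Ny(t)$ lies close to a subspace of dimension $N^{3-c}$, chosen from a family of $\exp(N^{3-c})$ subspaces that is independent of $z$. Since the covariance of $P_Nz$ is spread over $N^3$ modes, $P_Nz$ is almost orthogonal to all of them.

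To find the subspace, we divide space-time into cells and remove a set of cells with small boundary. Outside this set, a localized form of the interaction Morawetz estimate of \cite{CKSTT04,CKSTT08} excludes concentration at very high frequencies. There $P_Nu$ approximately solves a linear equation whose potential has small metric entropy. The removed region acts only through its boundary. Linear flows with a solution-dependent potential also appear in \cite{Bri,DNY}, where the potential is made independent of the high-frequency randomness. Here it is not independent, and we use a union bound.

\begin{remark}\rm
We have not optimized $\eps$, and the proof gives a small value. The pointwise bound in (H1) is used to spread the rough part over many modes. We make no claim for a general $\phi\in\HS(L^2;H^s)$ with $s<1$.
\end{remark}

Section \ref{S2} contains the function spaces and the probabilistic tools. In Section \ref{S3} we control the solution in terms of $\|y\|_{H^1}$. Section \ref{S4} estimates the cross term, and Section \ref{S5} proves Theorem \ref{THM}.

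\section{Preliminary results and function spaces}\label{S2}
We fix $T>0$ and take $\eps\le1/400$. Time intervals are compact subintervals of $[0,T]$. Constants may depend on $T$, on $\eps$ and on the bounds in (H1) or (H2). Set $\hat f(n)=\jb{f,e_n}$. For dyadic $N\geq1$, the multiplier $P_{\le N}$ has a smooth radial symbol with values in $[0,1]$, equal to $1$ for $|n|\le N$ and to $0$ for $|n|\ge2N$. We put $P_{\le N}=0$ for $N<1$, $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$. Finally, $\D=i\partial_t+\Delta$, and $\I f(t)=\int_a^tS(t-t')f(t')dt'$, where $a$ is the left endpoint of the interval under consideration.

\subsection{Function spaces}\label{SS:spaces}
Let $\tilde f_n(t)=e^{it|n|^2}\hat f(t,n)$. Let $\|\cdot\|_{V^3(I)}$ be the sum of the supremum and the $3$-variation on $I$. For $f$ with right-continuous coefficients, define
\begin{gather*}
\|f\|_{Y^s(I)}^2=\sum_n\jb n^{2s}\|\tilde f_n\|_{V^3(I)}^2,\qquad
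\|f\|_{Z_0(I)}^4=\sum_NN^3\|P_Nf\|_{L^4(I\times\T^3)}^4,\\
\|f\|_{Z(I)}=\|f\|_{Z_0(I)}+\Big(\sum_NN^{-2}\|P_Nf\|_{L^\infty(I\times\T^3)}^4\Big)^{1/4}.
\end{gather*}
The space $Y^s$ is that of \cite{HTT} with $V^2$ replaced by $V^3$, which admits Brownian paths. It contains the space $X^s$ of \cite{HTT,IP,LOT}. An element of $Y^s$ with continuous coefficients belongs to $C(I;H^s)$. Minkowski's inequality gives $\|\I f\|_{Y^s}\les\|f\|_{L^1_tH^s}$.

\subsection{Strichartz and multilinear estimates}
For $p>10/3$ and any cube $Q\subset\Z^3$ of side $M$, we have $\|S(t)P_Qf\|_{L^p(I\times\T^3)}\les M^{3/2-5/p}\|f\|_2$, by \cite[Theorem 1.1]{KV} and Galilean invariance. The $L^2$-valued $V^3$ norm of $S(-t)f$ is bounded by $C\|f\|_{Y^0}$, and $V^3_{rc}\subset U^p$ for $p>3$ \cite{HHK}. Hence
\begin{equation}\label{Str}
\|P_Qf\|_{L^p(I\times\T^3)}\les M^{\frac32-\frac5p}\|P_Qf\|_{Y^0(I)} .
\end{equation}
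Using \eqref{Str} with $p=4$ and $p=7/2$, Bernstein's inequality and interpolation, we get
\begin{equation}\label{emb}
\|f\|_Z+\|f\|_{L^{7/2}_tL^\infty_x}\les\|f\|_{Y^1},\qquad
\|f\|_{L^8_{t,x}}+M^{\frac18}\|P_{>M}f\|_{L^8_{t,x}}\les\|f\|_Z .
\end{equation}
In particular, the Duhamel term in \eqref{mild} is defined coefficientwise for $u\in Z$. The next proof follows \cite{KV}.

\begin{lemma}\label{L:multi}
With any pattern of complex conjugates,
\[
\|\I(fu_1u_2u_3u_4)\|_{Y^0}\les\|f\|_{Y^0}\sum_{\sigma\in S_4}\|u_{\sigma(1)}\|_{Z_0}\|u_{\sigma(2)}\|_{Z_0}\|u_{\sigma(3)}\|_Z\|u_{\sigma(4)}\|_Z .
\]
\end{lemma}
\begin{proof}
The $3$-variation of a primitive is computed by testing against step functions whose values have $\ell^{3/2}$ norm one. These are bounded in $V^3$. So it suffices to estimate $\iint fu_1u_2u_3u_4\bar g$ for $\|g\|_{Y^0}\le1$.

Localize $u_j$ to frequency $N_j$, say with $N_1\ge N_2\ge N_3\ge N_4$, and split $f,g$ into cubes of side $N_1$. Each cube of $f$ interacts with $O(1)$ cubes of $g$. Put $f,g,u_1,u_2$ in $L^4$ and $u_3,u_4$ in $L^\infty$. By \eqref{Str} and Cauchy--Schwarz over the cubes, the contribution is at most a constant times
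\[
\|f\|_{Y^0}\Big(\frac{N_2}{N_1}\Big)^{\frac14}\Big(\frac{N_3}{N_2}\Big)^{\frac12}\Big(\frac{N_4}{N_2}\Big)^{\frac12}\prod_{j=1,2}N_j^{\frac34}\|P_{N_j}u_j\|_{L^4}\prod_{j=3,4}N_j^{-\frac12}\|P_{N_j}u_j\|_{L^\infty}.
\]
Young's and H\"older's inequalities in $\ell^4$ sum this over the $N_j$.
\end{proof}

Applying the lemma to $\NN(w+d)-\NN(w)$ and to its gradient gives
\begin{equation}\label{diff}
\|\I(\NN(w+d)-\NN(w))\|_{Y^1}\les(\|w\|_{Z_0}+\|d\|_{Z_0})(\|w\|_{Y^1}+\|d\|_{Y^1})^3\|d\|_{Y^1}.
\end{equation}

\begin{corollary}\label{C:lip}
Let $u,u'\in Y^0(I)$ have $Z(I)$ norms at most $A$. Suppose that $u=f-i\I\NN(u)$ and $u'=f'-i\I\NN(u')$. Then
\[
\|u-u'\|_{Y^0}\le C(A)\|f-f'\|_{Y^0},\qquad\|u\|_{Y^s}\le C(A,s)\|f\|_{Y^s},
\]
the latter whenever $s>0$ and $u\in Y^s$. If the $Y^1$ norms of $u,u'$ are at most $A$, the first estimate also holds in $Y^1$.
\end{corollary}
\begin{proof}
Since $P_N\NN(P_{\le N/32}u)=0$, Lemma \ref{L:multi} bounds $\|P_N\I\NN(u)\|_{Y^0}$ by $C\|u\|_{Z_0}\|u\|_Z^3\|P_{>N/32}u\|_{Y^0}$. Hence $\|\I\NN(u)\|_{Y^s}\les\|u\|_{Z_0}\|u\|_Z^3\|u\|_{Y^s}$ for $s>0$. Divide $I$ into $C(A,s)$ intervals on which the $Z_0$ norms are small. On each one, absorb the nonlinear term using this bound, Lemma \ref{L:multi} or \eqref{diff}.
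\end{proof}

We also need two elementary bounds. For $\lambda\in\R$, $k\in\Z^3\setminus\{0\}$ and $0<\vartheta<1$,
\begin{equation}\label{osc}
\Big|\int_Ia(t)e^{it\lambda}dt\Big|\les\|a\|_{C^{1/3}}\min(|I|,\jb\lambda^{-\frac13}),\qquad
\sum_{|n|\le4N}\jb{2n\cdot k-|k|^2}^{-\vartheta}\les N^{3-\vartheta}.
\end{equation}
For the first, translate $t$ by $\pi/\lambda$. For the second, sum first in a coordinate $n_j$ with $k_j\ne0$.

\subsection{Regularity of stochastic convolutions}\label{SS:noise}
In case (H1), let $\phi_2$ be the restriction of $\phi$ to the modes with $c_n\le C_0\jb n^{-5/2+\eps}$. In case (H2), let $\phi_2=0$. In both cases $\phi_1=\phi-\phi_2$ belongs to $\HS(L^2;H^1)$. Set
\[
\Psi=-i\int_0^tS(t-t')\phi_1dW,\qquad z=S(t)z_0-i\int_0^tS(t-t')\phi_2dW,\qquad\Phi=\Psi+z .
\]
Then $\Psi$ and $z$ are independent. Let $\|f\|_{\mathcal C^s}^2=\sum_n\jb n^{2s}\|\tilde f_n\|^2_{C^{1/2-\eps}([0,T])}$, and define
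\[
\Gamma=1+\|\Psi\|_{\mathcal C^1}+\sup_n\jb n^{\frac52-2\eps}\|\tilde z_n\|_{C^{1/2-\eps}}+\sup_NN^{1-2\eps}\big(\|P_Nz\|_{L^\infty_{t,x}}+\|P_N\Psi\|_{L^\infty_{t,x}}\big),
\]
where the last supremum is omitted in case (H2).

\begin{lemma}\label{L:noise}
We have $\E\,\Gamma\les1$, uniformly when $\phi,z_0$ are replaced by $P_{\le k}\phi,P_{\le k}z_0$.
\end{lemma}
\begin{proof}
The process $\tilde\Psi_n$ is $\|\phi_1^*e_n\|_2$ times a complex Brownian motion, which handles $\|\Psi\|_{\mathcal C^1}$. All moments of $\jb n^{5/2-\eps}\|\tilde z_n\|_{C^{1/2-\eps}}$ are bounded uniformly in $n$. So the first supremum is controlled by summing high moments.

In case (H1), the Gaussian fields $N^{1-\eps}P_Nz$ and $N^{1-\eps}P_N\Psi$ have bounded variance. Their increments have standard deviation $O(N|x-x'|+N|t-t'|^{1/2})$. Apply Kolmogorov's criterion on $O(N^5)$ parabolic cubes. The $p$th moments of their suprema are then $O_p(N^5)$, and we take $p$ large.
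\end{proof}

The definition of $\Gamma$ gives
\begin{equation}\label{zb}
\|z\|_{L^\infty_{t,x}}+\|z\|_Z+\|\Phi\|_{\mathcal C^{3/4}}+M^{-2\eps}\|P_{\le M}\Phi\|_{\mathcal C^1}+M^{-2\eps}\|P_{\le M}z\|_{\mathcal C^1}+M^{1-2\eps}\|P_{>M}\Phi\|_{\mathcal C^0}\les\Gamma .
\end{equation}

\subsection{Gaussian and covering estimates}\label{SS:tools}
We use three classical facts about a finite-dimensional Hilbert space.

(a) \emph{Gaussian concentration} \cite[Section 3.1]{LT}. If $G$ is a centered Gaussian vector whose covariance has operator norm at most $\sigma^2$, then $\PP\big(\|G\|>(\E\|G\|^2)^{1/2}+\sigma\lambda\big)\le e^{-c\lambda^2}$.

(b) \emph{Dual Sudakov inequality} \cite[Section 3.3]{LT}. Let $G$ be the standard Gaussian vector and $\|\cdot\|_*$ any norm. The unit ball contains a $\delta$-net for $\|\cdot\|_*$ of cardinality at most $\exp\big(C\delta^{-2}(\E\|G\|_*)^2\big)$.

(c) \emph{Maurey's lemma} \cite{Pis}. Let $\nu$ be a complex measure with total variation $\|\nu\|$, and suppose $\|\psi_\zeta\|\le A$ for all $\zeta$. For every $n$, the vector $\int\psi_\zeta\,d\nu(\zeta)$ is within $A\|\nu\|n^{-1/2}$ of the span of $n$ of the $\psi_\zeta$. This follows by sampling $n$ independent points from $|\nu|/\|\nu\|$.

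\section{Energy-critical NLS with a perturbation}\label{S3}
In this section and the next, $\Phi$ is a trigonometric polynomial in $x$, and no constant depends on its degree. We consider solutions $v\in C^1([0,t_*];C^\infty)$, $t_*\le T$, of
\begin{equation}\label{veq}
\D v=\NN(u)-\kappa u,\qquad u=v+\Phi,\qquad\kappa(t)=3\fint_{\T^3}|u|^4dx .
\end{equation}
We write $y=v+\Psi$, so that $u=y+z$. Suppose that
\begin{equation}\label{Rb}
\Gamma+\sup_{t\le t_*}\|v(t)\|_{H^1}\le R .
\end{equation}
Then Sobolev's inequality, \eqref{zb} and interpolation give
\begin{equation}\label{basic}
\|u\|_6+\|u\|_{H^{3/4}}\les R,\quad\|\partial_tv\|_{H^{-1}}\les R^5,\quad\|u(t)-u(t')\|_2\les R^5|t-t'|^{\frac13}.
\end{equation}

\begin{proposition}\label{P:smooth}
Under \eqref{Rb}, every interval $I\subset[0,t_*]$ satisfies
\[
\|\I(\NN(u)-\NN(y)-\kappa z)\|_{Y^1(I)}\le C(R)|I|^{\frac17}(1+\|y\|_{Y^1(I)})^4 .
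\]
\end{proposition}
\begin{proof}
Fix $N$ and put $\zeta=P_{>N/32}z$. Then
\[
P_N(\NN(u)-\NN(y)-\kappa z)=P_N\big(\NN(y+z-\zeta)-\NN(y)\big)+P_N\big(\NN(u)-\NN(u-\zeta)-\kappa\zeta\big).
\]
Every nonzero contribution to the first term contains a factor $z-\zeta$ and a factor $P_{>N/32}y$. Its $L^2_x$ norm is therefore at most $C\|P_{>N/32}y\|_2\|z\|_\infty(\|y\|_\infty+\|z\|_\infty)^3$. Square-sum with the weight $N$ and integrate in time. By \eqref{emb}, the result is acceptable.

For the second term let $\ell\sim N^{1/20}$ be dyadic and $u_\ell=P_{\le\ell}u$. We have $\|\zeta\|_\infty\les RN^{-1+2\eps}$. By Taylor's formula and \eqref{emb},
\[
\NN(u)-\NN(u-\zeta)-\kappa\zeta=3\Big(|u_\ell|^4-\fint|u_\ell|^4\Big)\zeta+2|u_\ell|^2u_\ell^2\bar\zeta+E,
\]
where $\|E\|_{L^2_{t,x}}\le C(R)N^{-1+2\eps}\ell^{-1/8}(1+\|y\|_{Y^1})^4$. Since $2\eps<1/160$, the bound $|I|^{1/2}N\|E\|_{L^2_{t,x}}$ is summable in $N$.

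Expand the two coefficients in Fourier series. There are $O(\ell^3)$ terms $a(t)e^{ik\cdot x}$, each with $\|a\|_{C^{1/3}}\le C(R)$ by \eqref{basic}. For $|n|\sim N$, we must estimate the $V^3$ norm of the primitive of
\[
a(t)\tilde\zeta_{n-k}(t)e^{it(2n\cdot k-|k|^2)}\quad(k\ne0),\qquad\text{or of}\qquad a(t)\overline{\tilde\zeta_{k-n}(t)}e^{it(|n|^2+|n-k|^2)}.
\]
Call the phase $\lambda$. By \eqref{osc}, this norm is at most $C(R)N^{-5/2+2\eps}|I|^{1/3}\jb\lambda^{-2/9}$. In both cases $\sum_{|n|\sim N}\jb\lambda^{-4/9}\les N^{3-4/9}$. The total contribution to the $Y^1$ norm is thus at most $C(R)|I|^{1/3}\ell^3N^{2\eps-2/9}$, which is summable.
\end{proof}

We recall the deterministic global theory \cite[Theorem 6.1 and Proposition 3.3]{IP}.

\begin{lemma}\label{L:IP}
If $\|w_0\|_{H^1}\le R$, then \eqref{NLS} has a global solution $w$ with $w(t_0)=w_0$, and $\|w\|_{X^1([t_0,t_0+1])}\le C(R)$.
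\end{lemma}

\begin{proposition}\label{P:bound}
Under \eqref{Rb}, we have $\|v\|_{Y^1([0,t_*])}+\|u\|_{Z([0,t_*])}\le C(R)$.
\end{proposition}
\begin{proof}
Let $I=[t_0,t_1]\subset[0,t_*]$ with $|I|\le\tau\le1$. Let $w$ solve \eqref{NLS} with $w(t_0)=y(t_0)$, and put $d=y-w$. On $I'=[a,b]\subset I$,
\begin{align*}
d={}&S(t-a)d(a)-i\I(\NN(w+d)-\NN(w))-i\I(\NN(u)-\NN(y)-\kappa z)\\
&+i\I(\kappa y)+\Psi(t)-S(t-a)\Psi(a).
\end{align*}
The second line has $Y^1(I')$ norm at most $C(R)\tau^{1/3}$. As long as $\|d\|_{Y^1(I')}\le1$, Lemma \ref{L:IP}, \eqref{diff} and Proposition \ref{P:smooth} give
\[
\|d\|_{Y^1(I')}\le\|d(a)\|_{H^1}+C_R\tau^{\frac17}+C_R\big(\|w\|_{Z_0(I')}+\|d\|_{Y^1(I')}\big)\|d\|_{Y^1(I')}.
\]
Divide $I$ into $n(R)$ intervals on which $C_R\|w\|_{Z_0}\le1/4$. The norm $\|d\|_{Y^1([a,b])}$ is continuous in $b$. For $\tau=\tau(R)$ small, a continuity argument therefore bounds it by $4^jC_R\tau^{1/7}$ on the $j$th interval. Hence $\|y\|_{Y^1(I)}\le C(R)$. Cover $[0,t_*]$ by such intervals and use \eqref{emb} and \eqref{zb}.
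\end{proof}

\section{Energy exchange with the rough part}\label{S4}
Throughout this section we assume (H1) and set $\g=1/100$.

\begin{proposition}\label{P:main}
Let $\eps$ be a sufficiently small absolute constant, and fix $v_0\in C^\infty(\T^3)$. For all large dyadic $N$ there is an event $\Sigma_N$, with $\PP(\Sigma_N^c)\le e^{-N}$, on which the following holds. If $\Gamma\le N^\eps$, and $v$ solves \eqref{veq} on some $[0,t_*]\subset[0,T]$ with $v(0)=v_0$ and $\sup_t\|v(t)\|_{H^1}\le N^{5\eps}$, then
\[
|\jb{y(t_*),P_Nz(t_*)}_{H^1}|\le N^{-\g/16}.
\]
The threshold for $N$ does not depend on $v_0$ or on the degree of $\Phi$.
\end{proposition}

We write $X\lea X'$ for $X\les N^{C\eps}X'$, where the exponent $C$ is absolute and in particular independent of $\eps$. A quantity is \emph{negligible} if it is $O_A(N^{-A})$ for every $A$. The parameters are
\[
L\sim N^{1-3\g},\qquad K\sim N^{1+\g},\qquad B=N^{3/10},\qquad m=N^{-3-\g/2},\qquad r\sim N^{-1+\eps},
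\]
with $L,K$ dyadic and $2\pi/r$ an integer. Convolution kernels at scale $O(1/N)$ are negligible beyond distance $r$, and we omit the resulting errors. We also use that $S(t)P_{\le4N}$ is bounded on $L^\infty$ for $|t|\le N^{-2}$.

Let $v$ be as in the proposition, so that the right-hand sides in \eqref{basic} carry constants $\lea1$. Put $t_j=jN^{-2}$, and let $t_J$ be the last such time not exceeding $t_*$. We work on $[0,t_J]$.

Partition $\T^3$ into cubes $q$ of side $r$, and let $\lambda q$ denote the concentric dilate. A \emph{cell} is a set $I_j\times q$ with $I_j=[t_j,t_{j+1}]$ and $0\le j<J$. We add two layers of dummy cells, $j=-1$ and $j=J$. Two cells are \emph{adjacent} if they share a face in space or in time. For a set $\B$ of non-dummy cells, $\partial\B$ is the set of adjacent pairs with exactly one member in $\B$. Following each column to a dummy layer shows that $\partial\B$ determines $\B$. It also shows that each layer contains at most $\#\partial\B$ cells of $\B$.

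Fix a Schwartz function $\rho\ge0$ on $\R^3$ with integral one and Fourier support in the unit ball. Put $\rho_N=N^3\rho(N\cdot)$.

\subsection{The exceptional set}
Let $h=P_{>K}v$ and $\beta=u-h=P_{\le K}v+\Phi$. Then
\begin{gather}
\D h=\NN(u)-P_{\le K}\NN(u)-\kappa h-\kappa P_{>K}\Phi,\label{heq}\\
\|h\|_2\lea K^{-1},\qquad\|h\|_5^5\le\|h\|_2^{1/2}\|h\|_6^{9/2}\lea K^{-1/2}.\label{hb}
\end{gather}

\begin{lemma}\label{L:bad}
There is a set $\B$ of cells with $\#\partial\B\lea N^{3-\g/2}$ such that, on $\G=\bigcup_{I\times q\notin\B}I\times10q$,
\[
|P_{\le L}v|+|P_{\le K}v|\les B\qquad\text{and}\qquad\iint_\G|h|^5\lea N^{-1-\g/4}.
\]
\end{lemma}
\begin{proof}
{\bf Step 1: large amplitudes.} For $M\in\{L,K,4K\}$ let $f_M=|P_{\le M}v|^4$. By H\"older's inequality and \eqref{basic},
\[
\|f_M\|_1+\|\nabla f_M\|_1\lea1,\qquad\|\partial_tf_M\|_1\lea K .
\]
Put $f(I\times q)=\max_M\sup_{I\times100q}f_M$, and $f=0$ on dummy cells. A trigonometric polynomial $G$ of degree $O(K)$ satisfies $\sum_q\sup_{102q}|G|\les K^3\|G\|_1$. The oscillation of $f_M$ on $I_j\times102q$ is at most
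\[
2\int_{I_j}\sup_{102q}|\partial_tf_M|\,dt+Cr\sup_{102q}|\nabla f_M(t_j)|.
\]
Sum this over all cells, and use the bound on $\|f_M\|_1$ for the first and last layers. We obtain
\[
\sum_{Q,Q'\text{ adjacent}}|f(Q)-f(Q')|\lea K^3(K+N^2r)\lea K^4 .
\]
The left side dominates $\int_{B^4}^{2B^4}\#\partial\{f>\lambda\}\,d\lambda$. So for some $\lambda\in[B^4,2B^4]$, the set $\B_0=\{f>\lambda\}$ satisfies $\#\partial\B_0\lea K^4B^{-4}\les N^{2.84}$. If $I\times q\notin\B_0$, then on $I\times100q$,
\begin{equation}\label{amp}
|P_{\le L}v|+|P_{\le K}v|+|P_{\le4K}h|\les B,\qquad|\beta|\lea B .
\end{equation}

\smallskip\noindent
{\bf Step 2: large local mass.} Let $\omega_q=\rho_N*\mathbf 1_{40q}$ and $\mu_q(t)=\int\omega_q|h|^2$. The weight is at least $1/2$ on $20q$, is negligible outside $50q$, and has frequencies at most $N$. By \eqref{heq},
\[
\tfrac12\mu_q'=\int\nabla\omega_q\cdot\Im(\bar h\nabla h)+\int\omega_q\Im\big(|u|^4\bar h\beta-\bar hP_{\le K}\NN(u)-\kappa\bar hP_{>K}\Phi\big).
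\]
In the term containing $P_{\le K}\NN(u)$, frequency supports allow us to replace $h$ by $P_{\le4K}h$. If $I\times q\notin\B_0$, then \eqref{amp} and $|\NN(u)|\les|h|^5+|\beta|^5$ bound the two nonlinear terms by
\[
\lea B\|h\|_{L^5(60q)}^5+B^2\|\beta\|_{L^6(60q)}^3\big(\|h\|_{L^2(60q)}+\|P_{\le4K}h\|_{L^2(60q)}\big).
\]
Now sum over the cells, using $\sup_{I_j}\mu_q\le\mu_q(t_j)+\int_{I_j}|\mu_q'|$ and \eqref{hb}:
\[
\sum_{I\times q\notin\B_0}\sup_I\mu_q\lea N^2K^{-2}+NK^{-1}+BK^{-\frac12}+B^2K^{-1}\lea N^{-\g}.
\]
Hence $\sup_I\mu_q>m$ for only $\lea N^{3-\g/2}$ of these cells. Let $\B$ be their union with $\B_0$. Then $\#\partial\B\lea N^{3-\g/2}$.

\smallskip\noindent
{\bf Step 3: interaction Morawetz estimate.} For a smooth, compactly supported $\varphi$ on $\R^3$, put
\[
\A(x)=\int\frac{x-x'}{|x-x'|}|\varphi(x')|^2dx',\qquad\mathcal M=\int\A\cdot\Im(\bar\varphi\nabla\varphi),\qquad\{f,g\}=\Re(f\nabla\bar g-g\nabla\bar f).
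\]
The interaction Morawetz inequality \cite{CKSTT04,CKSTT08} states that
\begin{equation}\label{Mor}
\mathcal M'\ge4\pi\|\varphi\|_4^4+\int\A\cdot\{\D\varphi,\varphi\}-2\|\Im(\bar\varphi\,\D\varphi)\|_1\|\varphi\|_2\|\nabla\varphi\|_2 .
\end{equation}
It follows from the local conservation laws for mass and momentum, the convexity of $|x|$, and $-\Delta^2|x|=8\pi\delta$.

Fix $I\times q\notin\B$. Choose $\eta$ equal to $1$ on $10q$ and supported in $11q$, with $0\le\eta\le1$ and $|\nabla^j\eta|\les N^j$. Take $\varphi=\eta h$, and set
\[
E_q(t)=\int_{20q}\big(1+|\nabla h|^2+N^2|h|^2+|h|^6+|\beta|^6+|\nabla P_{\le K}v|^2\big).
\]
Then $\sum_qE_q(t)\lea1$ and $E_q\gtrsim N^{-3}$. For $t\in I$, Step 2 and the interpolation inequality in \eqref{hb} give
\begin{equation}\label{loc}
\|\varphi\|_2^2+\|\A\|_\infty\les m,\qquad\|\nabla\varphi\|_2^2\les E_q,\qquad\|h\|_{L^5(20q)}^5\les\min\big(m^{\frac14}E_q^{\frac34},N^{-\frac12}E_q\big).
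\end{equation}
We claim that on $I$,
\begin{equation}\label{claim}
\|\varphi\|_4^4-\mathcal M'\lea mNE_q .
\end{equation}
By \eqref{heq}, we have $\D\varphi=\eta\NN(u)-\kappa\varphi+G$, where
\[
G=[\Delta,\eta]h-\eta P_{\le K}\NN(u)-\kappa\eta P_{>K}\Phi .
\]
The term $\kappa\varphi$ does not contribute to \eqref{Mor}. We treat the other two in turn.

\emph{The term $G$.} Bernstein's inequality, \eqref{amp} and \eqref{loc} give
\[
\|\eta P_{\le K}\NN(u)\|_2\lea K^{\frac32}m^{\frac14}E_q^{\frac34}+B^2E_q^{\frac12}\lea NE_q^{\frac12}.
\]
Hence $\|G\|_2\lea NE_q^{1/2}$. Integration by parts gives $\int\A\cdot\{G,\varphi\}=\Re\int\bar G(2\A\cdot\nabla\varphi+\varphi\Div\A)$. Moreover $\Div\A=2|x|^{-1}*|\varphi|^2$, so Minkowski's and Hardy's inequalities give $\|\varphi\Div\A\|_2\les m\|\nabla\varphi\|_2$. Both contributions of $G$ to \eqref{Mor} are therefore $O(m\|G\|_2\|\nabla\varphi\|_2)\lea mNE_q$.

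\emph{The term $\eta\NN(u)$ in the last part of \eqref{Mor}.} We have $|\Im(\bar\varphi\,\eta\NN(u))|\les\eta^2(|\beta||h|^5+|\beta|^5|h|)$. Its contribution is thus
\[
\lea m^{\frac12}E_q^{\frac12}\big(B\|\varphi\|_4^2E_q^{\frac12}+B^2m^{\frac12}E_q^{\frac12}\big).
\]
By Young's inequality, this is at most $\|\varphi\|_4^4$ plus a term $\lea B^2mE_q$.

\emph{The term $\eta\NN(u)$ in the bracket.} Use $\{\eta\NN(u),\eta h\}=\eta^2\{\NN(u),u-\beta\}$ and $\{\NN(u),u\}=-\frac23\nabla|u|^6$. The contribution equals
\begin{equation}\label{brk}
\int\Div(\eta^2\A)\Big(\frac23|u|^6-\Re(\NN(u)\bar\beta)\Big)-2\int\eta^2\A\cdot\Re(\NN(u)\nabla\bar\beta).
\end{equation}
In the first integral, the part containing $\nabla\eta$ is $O(mNE_q)$. For the rest, note that $\Div\A\ge0$ and $\frac23|u|^6-|u|^5|\beta|\ge-C|\beta|^6$. The negative part is therefore
\[
\lea B^6\int_{11q}\Div\A\les B^6r^2\|\varphi\|_2^2\lea N^{-2.2}E_q\le mNE_q .
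\]

In the second integral write $\beta=\beta_1+P_{>N^{100}}\Phi$. On $11q$ we have $\|\nabla\beta_1\|_\infty\lea KB$ and $\|\nabla\beta_1\|_2\lea E_q^{1/2}$. By \eqref{loc}, the contribution of $\beta_1$ is $\lea m(KBN^{-1/2}+B^2)E_q\les mNE_q$.

For the tail, Hardy's inequality gives $\|\nabla\A\|_\infty\lea1$. Translation by $a$ changes $\NN(u)$ in $L^1$ by $O(\|u\|_6^4\|u\|_{H^{3/4}}|a|^{1/4})$. So the part of $\eta^2\A\NN(u)$ at frequencies $\sim M$ has $L^1$ norm $\lea NM^{-1/4}$. Since $\|\nabla P_M\Phi\|_\infty\lea M^{2\eps}$, the tail contributes $\lea N^{-24}\les mNE_q$. This proves \eqref{claim}.

Finally, $|\mathcal M|\les m\|\varphi\|_2\|\nabla\varphi\|_2\les mN^{-1}E_q$ at the endpoints of $I$. Integrate \eqref{claim} over $I$ and sum over the cells, of which there are $O(N^2)$ layers. We get $\iint_\G|h|^4\lea mN=N^{-2-\g/2}$. Cauchy--Schwarz and $\|h\|_6\lea1$ finish the proof.
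\end{proof}

\subsection{Linearization outside the exceptional set}
For a path $f$, define $f^\flat$ by letting $S(-t)f^\flat(t)$ interpolate $S(-t)f(t)$ linearly between the times $t_j$. Set
\[
b=P_{\le L}(v+\Phi^\flat),\qquad w=P_N(v+\Phi^\flat).
\]
Then $w(t_j)=P_Nu(t_j)$. From \eqref{zb} and \eqref{basic} we obtain, uniformly in time,
\begin{equation}\label{bb}
\begin{gathered}
\|b\|_{H^1}\le N^{6\eps},\qquad\|\partial_tb\|_2+\|\Delta b\|_2\lea N,\qquad\|u-b\|_2\lea L^{-1},\\
\|w\|_2\lea N^{-1},\qquad\|P_Nu-w\|_2\lea N^{-2},\qquad\|\D w\|_{6/5}\lea1 .
\end{gathered}
\end{equation}
Also $|b|\lea B$ on $\G$. Since $b=P_{\le N}b$, it follows that $|\nabla b|\lea NB$ on $\G'=\bigcup_{I\times q\notin\B}I\times3q$.

Consider the trigonometric polynomials with frequencies $|n|\le2L$, with the $H^1$ norm. The standard Gaussian vector of this space has pointwise variance $O(L)$, so its expected supremum is $O(\sqrt{L\log L})$. By fact (b) of Subsection \ref{SS:tools}, the ball of radius $N^{6\eps}$ contains an $N^{-\g}$-net $\mathfrak N$ for the $L^\infty$ norm, with
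\begin{equation}\label{net}
\log\#\mathfrak N\lea LN^{2\g}\sim N^{1-\g}.
\end{equation}
Choose $b_j\in\mathfrak N$ with $\|b(t_j)-b_j\|_\infty\le N^{-\g}$. For $t_j\le t<t_{j+1}$ define
\[
V=3|b_j|^4-3\fint|b_j|^4,\qquad\chi=\chi_j=\rho_N*\sum_{q:\,I_j\times q\notin\B}\mathbf 1_q .
\]
Then $\|V\|_\infty\lea L^2$, so $\|V\|_\infty\les N^2$ for small $\eps$. The function $\chi$ takes values in $[0,1]$ and is negligible outside $\G'$.

Let $\Pi$ be the orthogonal projection of $L^2$ onto the space $\mathcal H$ of functions with frequencies $|n|\le4N$. Let $U(t,t')$ be the unitary propagator on $\mathcal H$ of $\D f=\Pi Vf$. Put
\[
\psi_{t,x}=U(t_J,t)\Pi\delta_x,\qquad\mathcal Tf=U(t_J,0)P_Nf(0)-i\int_0^{t_J}U(t_J,t)\chi P_N\D f^\flat\,dt .
\]
These objects depend only on $J$, $(b_j)$ and $\B$.

\begin{lemma}\label{L:rep}
There are complex measures $\nu_1,\nu_2$ on $[0,t_J]\times\T^3$ such that
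\begin{equation}\label{rep}
P_Nu(t_J)=U(t_J,0)P_Nv_0+\mathcal T\Phi+\int\psi_{t,x}\,d(\nu_1+\nu_2).
\end{equation}
Here $\|\nu_1\|\lea N^{-1-\g/4}$ and $\|\nu_2\|\les N^C$. The measure $\nu_2$ is supported on the sets $I\times3q$ for which $I\times q$ is a non-dummy member of a pair in $\partial\B$.
\end{lemma}
\begin{proof}
Call a function \emph{small} if its $L^1(\G')$ norm is $\lea N^{-1-\g/4}$. All functions below are polynomially bounded in $L^1$ on the whole domain. Put $V_1=3|b|^4$ and $V_2=2|b|^2b^2$. On each time slice of $\G$,
\begin{equation}\label{Vb}
\|V_i\|_2\lea B,\qquad\|V_i\|_6+\|\nabla V_i\|_2\lea B^3\qquad(i=1,2).
\end{equation}

Expand
\[
\NN(u)=\NN(b)+V_1(u-b)+V_2\overline{(u-b)}+O(|b|^3|u-b|^2+|u-b|^5).
\]
Since $L\ll N$, we have $P_Nb=P_N\NN(b)=0$. Write $u-b=h+(\beta-b)$. By Lemma \ref{L:bad}, the $L^1(\G)$ norm of the remainder is $\lea B^3L^{-2}+N^{-1-\g/4}$, and $B^3L^{-2}\sim N^{-1.04}$. So its image under $P_N$ is small.

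Commuting $P_N$ with $V_i$ costs $N^{-1}\|\nabla V_i\|_2\|u-b\|_2\lea N^{-1.07}$. Replacing $P_Nu$ by $w$ costs $\lea BN^{-2}$. On time slices of $\G$, the bounds \eqref{bb} and the choice of $b_j$ give $\|V_1-\kappa-V\|_2\lea B^3N^{-1}+N^{-\g}$. Therefore
\[
\D w=Vw+V_2\bar w+P_N\D\Phi^\flat+E_1,\qquad E_1\text{ small}.
\]

We remove $V_2\bar w$ by a normal form. Let $p=\frac12\Delta^{-1}\bar w$ and $w'=w-V_2p$. Since $\D\bar w=2\Delta\bar w-\overline{\D w}$, we have
\begin{gather*}
\D w'=Vw'+P_N\D\Phi^\flat+E_2,\\
E_2=E_1+VV_2p+\tfrac12V_2\Delta^{-1}\overline{\D w}-(\D V_2)p-2\nabla V_2\cdot\nabla p .
\end{gather*}
We know that $\|p\|_2\lea N^{-3}$ and $\|\nabla p\|_2+\|\Delta^{-1}\D w\|_{6/5}\lea N^{-2}$. On slices of $\G'$ we have $|V|\lea B^4$, and
\[
|\D V_2|\les|b|^3(|\partial_tb|+|\Delta b|)+|b|^2|\nabla b|^2
\]
has $L^2$ norm $\lea NB^3$. Together with \eqref{Vb}, these bounds show that the four new terms have $L^1(\G')$ norm $\lea B^5N^{-3}+B^3N^{-2}\les N^{-1.1}$. Thus $E_2$ is small.

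Both $\chi w'$ and $V\chi w'$ belong to $\mathcal H$. Inside each $I_j$ we therefore have
\[
(\D-\Pi V)(\chi w')=\chi P_N\D\Phi^\flat+\chi E_2+[\Delta,\chi]w'.
\]
At an interior time $t_j$, the function $\chi w'$ jumps by $(\chi_j-\chi_{j-1})w'(t_j)$. At $t=0$ and $t=t_J$ it differs from $w$ by $(\chi-1)w-\chi V_2p$. Apply Duhamel's formula, and write each source $f\in\mathcal H$ as $\int f(x)\Pi\delta_x\,dx$.

Put $\chi E_2$ and the two endpoint terms $\chi V_2p$ into $\nu_1$; the latter have $L^1$ norm $\lea BN^{-3}$. The remaining sources are $[\Delta,\chi]w'$, the jumps, and the endpoint terms $(\chi-1)w$. They are negligible outside the sets $I\times3q$ in the statement. Put their restrictions to those sets into $\nu_2$, and the negligible parts into $\nu_1$.
\end{proof}

\begin{lemma}\label{L:HS}
For $0\le t'\le t\le t_J$, we have $\|U(t,t')-S(t-t')\|_{\HS(\mathcal H)}\lea N^{\frac32-\frac\g2}$.
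\end{lemma}
\begin{proof}
Let $\ell\sim N^{2\g}$ be dyadic and $V^0=P_{\le\ell}(3|u|^4-\kappa)$. Let $U^0$ be the propagator associated with $V^0$. By \eqref{basic} and \eqref{bb},
\[
\|V-V^0\|_1\lea\|b_j-u\|_2+\ell^{-1/2}\lea N^{-\g}.
\]
The trace norm of $\Pi f\Pi$ is $O(N^3\|f\|_1)$. By Duhamel's formula, $U-U^0$ has trace norm $\lea N^{3-\g}$. Its operator norm is at most $2$, so $\|U-U^0\|_\HS^2\lea N^{3-\g}$.

Next put $A(t)=S(-t)\Pi V^0(t)\Pi S(t)$, $\mathcal A(t)=\int_{t'}^tA$ and $\mathcal U(t)=S(-t)U^0(t,t')S(t')$. Then $i\mathcal U'=A\mathcal U$, and integration by parts gives
\[
\mathcal U(t)-1=-i\mathcal A(t)\mathcal U(t)+\int_{t'}^t\mathcal AA\,\mathcal U .
\]
The potential $V^0$ has mean zero and $O(\ell^3)$ Fourier coefficients, each with $C^{1/3}$ norm $\lea1$ by \eqref{basic}. Hence $\|A\|\lea\ell^3$, and \eqref{osc} gives $\|\mathcal A\|_\HS^2\lea\ell^3N^{7/3}$. So $\|\mathcal U-1\|_\HS\lea\ell^{9/2}N^{7/6}\les N^{3/2-\g/2}$.
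\end{proof}

\subsection{Proof of Proposition \ref{P:main}}
{\bf Step 1: a low-dimensional approximation.} On $I_j$ we have
\[
\psi_{t,x}=U(t_J,t_j)e^{i(t-t_j)H_j}\Pi\delta_x,
\]
where $H_j=-\Delta+\Pi V$ has norm $O(N^2)$ on $\mathcal H$. Expand in $(t,x)$ about the center of a cell $Q=I_j\times q$, to order $d=\lceil N^{2\eps}\rceil$. On $I_j\times3q$ the Taylor remainder is $O(N^{3/2}(CN^\eps)^d/d!)$, which is negligible. The Taylor coefficients span a space $\mathcal V_Q$ with $\dim\mathcal V_Q\lea1$.

Apply Maurey's lemma to $\nu_1$, with $\|\psi_{t,x}\|_2\les N^{3/2}$ and $n\sim N^{3-\g/4}$. The error is
\[
\lea N^{\frac32}N^{-1-\frac\g4}N^{-\frac32+\frac\g8}=N^{-1-\frac\g8}.
\]
Let $\mathcal S$ consist of cells containing the $n$ chosen points, together with the cells that carry $\nu_2$. For $\pi=(J,(b_j),\B,\mathcal S)$ define
\[
\mathcal V_\pi=\sum_{Q\in\mathcal S}\mathcal V_Q+\mathbb C\big(U(t_J,0)P_Nv_0+\mathcal T\Psi\big),\qquad G_\pi=\mathcal Tz-P_Nz(t_J).
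\]
Subtracting $P_Nz(t_J)$ from \eqref{rep}, we obtain
\begin{equation}\label{dist}
\operatorname{dist}_{L^2}\big(P_Ny(t_J),\mathcal V_\pi\big)\lea\|G_\pi\|_2+N^{-1-\g/8}.
\end{equation}

Let $\mathfrak P$ be the set of all tuples $\pi$ with $J\le TN^2$ and $b_j\in\mathfrak N$ that satisfy the following, with the constants obtained above:
\[
\#\partial\B\lea N^{3-\g/2},\qquad\#\mathcal S\lea N^{3-\g/4},\qquad\text{the bound in Lemma \ref{L:HS}}.
\]
This set is deterministic, and it contains the tuple produced by any $v$ as in the proposition. There are $O(N^5)$ cells, so \eqref{net} gives
\begin{equation}\label{count}
\log\#\mathfrak P\lea N^{3-\g/4},\qquad\dim\mathcal V_\pi\lea N^{3-\g/4}\quad(\pi\in\mathfrak P).
\end{equation}

\smallskip\noindent
{\bf Step 2: Gaussian estimates.} Fix $\pi\in\mathfrak P$ and put $\zeta_j=S(-t_j)P_Nz(t_j)$. Then
\[
G_\pi=\big(U(t_J,0)-S(t_J)\big)\zeta_0+\sum_{j<J}\fint_{I_j}\big(U(t_J,t)\chi-S(t_J-t)\big)S(t)\,dt\;(\zeta_{j+1}-\zeta_j).
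\]
The vectors $\zeta_0$ and $\zeta_{j+1}-\zeta_j$ are independent centered Gaussians. By (H1), their covariances have norms $\lea N^{-5}$ and $\lea N^{-7}$, respectively.

The operators applied to them have norm at most $2$. On frequencies $|n|\le2N$, their Hilbert--Schmidt norms are $\lea N^{3/2-\g/4}$. This follows from Lemma \ref{L:HS} and from $\|1-\chi\|_2^2\les r^3\#\partial\B\lea N^{-\g/2}$. So $G_\pi$ has covariance of norm $\lea N^{-5}$, and $\E\|G_\pi\|_2^2\lea N^{-2-\g/2}$.

Let $\zeta$ be the restriction of $(1-\Delta)z(t_J)$ to the frequencies $N/2\le|n|\le2N$. Its covariance has norm $\lea N^{-1}$. The space $\mathcal V_\pi$ depends on the randomness only through $\Psi$, which is independent of $\zeta$. Conditionally on $\Psi$, the projection $\Pi_{\mathcal V_\pi}\zeta$ is thus Gaussian, with second moment $\lea N^{2-\g/4}$.

Apply Gaussian concentration to both vectors with $\lambda^2=C(\log\#\mathfrak P+N)$, and take a union bound. By \eqref{count}, there is an event $\Sigma_N$ with $\PP(\Sigma_N^c)\le e^{-N}$ on which
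\begin{equation}\label{gauss}
\|G_\pi\|_2\lea N^{-1-\g/8},\qquad\|\Pi_{\mathcal V_\pi}\zeta\|_2\lea N^{1-\g/8}\qquad\text{for all }\pi\in\mathfrak P .
\end{equation}

\smallskip\noindent
{\bf Step 3: conclusion.} Let $X(t)=\jb{y(t),P_Nz(t)}_{H^1}$, so that $X(t_J)=\jb{P_Ny(t_J),\zeta}$. We have $\|P_Ny\|_2\lea N^{-1}$ and $\|\zeta\|_2\lea N$. Split $P_Ny(t_J)$ along $\mathcal V_\pi$ and its orthogonal complement. On $\Sigma_N$, \eqref{dist} and \eqref{gauss} give $|X(t_J)|\lea N^{-\g/8}$.

It remains to pass from $t_J$ to $t_*$. Between these times, $S(-t)\Psi$ and $S(-t)P_Nz$ change by $\lea N^{-1}$ in $H^1$. The change of $S(-t)v$ contributes
\[
\int_{t_J}^{t_*}\|\NN(u)-\kappa u\|_1\,\|S(t-t_*)(1-\Delta)P_Nz(t_*)\|_\infty\,dt\lea N^{-1}.
\]
Hence $|X(t_*)|\les N^{C\eps-\g/8}$ with $C$ absolute. We now fix $\eps$ so small that $C\eps<\g/16$, and take $N$ large. \qed

\section{Proof of global well-posedness}\label{S5}
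For dyadic $k$, consider \eqref{SNLS} with $\phi$ and $u_0+z_0$ replaced by $P_{\le k}\phi$ and $P_{\le k}(u_0+z_0)$. A contraction argument in the algebra $H^2$ gives an adapted solution $u_k$, smooth in $x$, on a maximal interval $[0,\tau_k)$. If $\tau_k<\infty$, its $H^2$ norm blows up.

Let $\theta_k(t)=3\int_0^t\fint|u_k|^4$ for $t<\tau_k$, and $\theta_k=0$ afterwards. By L\'evy's characterization, $\widetilde W=\int e^{i\theta_k}dW$ is again a cylindrical Wiener process for the given filtration. In particular, it is independent of $z_0$. Define $\Psi,z,\Phi,\Gamma$ as in Subsection \ref{SS:noise}, using $\widetilde W$ and the truncated operators and data. Then
\[
v_k=e^{i\theta_k}u_k-\Phi
\]
solves \eqref{veq}, with $v_k(0)=P_{\le k}u_0$.

\begin{proposition}\label{P:energy}
Almost surely $\tau_k>T$. The random variables $\|v_k\|_{Y^1([0,T])}+\|u_k\|_{Z([0,T])}$ are bounded in probability, uniformly in $k$ and for $u_0$ in bounded subsets of $H^1$.
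\end{proposition}
\begin{proof}
We drop $k$, and use the notation $u=v+\Phi=y+z$ of \eqref{veq} for the gauged solution. Put
\[
D=\tfrac12\|y\|_{H^1}^2+\tfrac16\|u\|_6^6,\qquad
\mathcal E=\tfrac12\|u\|_{H^1}^2+\tfrac16\|u\|_6^6-\tfrac12\|z\|_{H^1}^2=D+\Re\jb{y,z}_{H^1}.
\]
For large $R$, let $\sigma$ be the minimum of $T$ and the first time at which $D\ge R$.

We first check that $\sigma<\tau_k$ almost surely. Otherwise $\|v\|_{H^1}$ is bounded on $[0,\tau_k)$ and $\tau_k\le T$. The $Z$ norm is unchanged by the factor $e^{i\theta_k(t)}$, so Proposition \ref{P:bound} bounds the $Z$ norm of $u_k$ up to time $\tau_k$. Corollary \ref{C:lip} with $s=2$ then rules out blow-up.

We have $\E D(0)+\E|\mathcal E(0)|\les1$. Indeed, $\|z_0\|_6$ has bounded moments, and $\jb{u_0,z_0}_{H^1}$ has variance $O(\|u_0\|_{H^1}^2)$.

The drift in \eqref{veq} conserves mass and energy. In It\^o's formula for $\mathcal E$, the corrections involving $\|\phi_2\|^2_{\HS(L^2;H^1)}$ cancel. What remains is
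\[
d\mathcal E=\Re\jb{y,-i\phi\,d\widetilde W}_{H^1}+\Re\jb{z,-i\phi_1d\widetilde W}_{H^1}+\Re\jb{\NN(u),-i\phi\,d\widetilde W}+O(1+\|u\|_6^4)\,dt .
\]
For the last term we used $\|\phi_1\|_{\HS(L^2;H^1)}^2+\sum_n\|\phi e_n\|_6^2\les1$.

The operator $\phi$ is bounded from $L^2$ to $H^1$. Before time $\sigma$, the quadratic variations of the first and third martingales therefore grow at rate $O(\|y\|_{H^1}^2+\|u\|_6^{10})=O(R^{5/3})$. The second martingale vanishes in case (H2). In case (H1), its expected rate is
\[
\les\sum_n\jb n^4\,\E|\hat z(n)|^2\,\|\phi_1e_n\|_2^2\les1 .
\]
Consequently,
\begin{equation}\label{Ito}
\E|\mathcal E(\sigma)|\les R^{5/6}.
\end{equation}

In case (H2) we have $\mathcal E=D$. In case (H1), let $N_0$ be the least dyadic number with $N_0\ge R^{1/(8\eps)}$, and consider the event
\[
\{D(0)<R\}\cap\{\Gamma\le R^{1/8}\}\cap\bigcap_{N>N_0}\Sigma_N .
\]
Its complement has probability $O(R^{-1/8})$, by Lemma \ref{L:noise} and Proposition \ref{P:main}. On this event, every $N>N_0$ satisfies $\Gamma\le N^\eps$ and $\sup_{t\le\sigma}\|v\|_{H^1}\le N^{5\eps}$. We may therefore apply Proposition \ref{P:main} with $t_*=\sigma$. With \eqref{zb}, this gives
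\[
|\jb{y(\sigma),z(\sigma)}_{H^1}|\les R^{\frac12}\,\Gamma N_0^{2\eps}+\sum_{N>N_0}N^{-\g/16}\les R^{7/8}.
\]
So on this event, $D(\sigma)\ge R$ forces $\mathcal E(\sigma)\ge R/2$.

In both cases, \eqref{Ito} now yields $\PP(D(\sigma)\ge R)\les R^{-1/8}$. Hence, outside an event of probability $O(R^{-1/8})$, we have $\sigma=T<\tau_k$ and $\Gamma+\sup_{t\le T}\|v\|_{H^1}\le R$. Apply Proposition \ref{P:bound} and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM}]
Let $f=S(t)(u_0+z_0)-i\int_0^tS(t-t')\phi\,dW$. Its coefficients $\tilde f_n$ are Brownian motions. As in Lemma \ref{L:noise}, $f\in Y^s([0,T])$ almost surely for each $s$ allowed in (i). Moreover, $u_k=P_{\le k}f-i\I\NN(u_k)$.

By Proposition \ref{P:energy} and Corollary \ref{C:lip}, the sequence $(u_k)$ is Cauchy in probability in $Y^0$. It is also bounded in probability in $Z\cap Y^s$. Let $u$ be its limit, which is adapted. Fatou's lemma along an almost surely convergent subsequence shows that $u\in Z\cap Y^s$, with the same bounds in probability. Hence $u\in C([0,T];H^s)$. By \eqref{emb},
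\[
\|\NN(u_k)-\NN(u)\|_{L^1_{t,x}}\les\|u_k-u\|_{L^2_{t,x}}(\|u_k\|_Z+\|u\|_Z)^4\longrightarrow0
\]
in probability, so $u$ satisfies \eqref{mild}. Corollary \ref{C:lip} gives pathwise uniqueness in $Y^0\cap Z$. Since $T$ is arbitrary, the solution is global.

If $u_0^j\to u_0$ in $H^1$, the bounds above are uniform in $j$. Corollary \ref{C:lip} then gives convergence in probability in $Y^0$, and in $Y^1$ in case (H2). Interpolating with the bound in $Y^{s'}$, where $s<s'<1-\eps$, completes the proof of (i).

The same interpolation shows that $u_k\to u$ in probability in $C([0,T];H^{3/4})\subset C([0,T];L^4)$. So $\theta_k\to\theta$ uniformly, in probability. By Doob's inequality and dominated convergence, the stochastic convolutions driven by $P_{\le k}\phi\,e^{i\theta_k}dW$ converge in probability in $C([0,T];L^2)$. Thus $v_k$ converges to the process in (ii). By Proposition \ref{P:energy} and Fatou's lemma, this process belongs to $Y^1([0,T])$. Its coefficients are continuous, so it belongs to $C([0,T];H^1)$.
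\end{proof}

\begin{thebibliography}{99}
\bibitem{BOP} \'A. B\'enyi, T. Oh, O. Pocovnicu, {\it On the probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$}, Trans. Amer. Math. Soc. Ser. B 2 (2015), 1--50.
\bibitem{Bri} B. Bringmann, {\it Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021), 8657--8697.
\bibitem{BLL} E. Brun, G. Li, R. Liu, {\it Global well-posedness of the energy-critical stochastic nonlinear wave equations}, J. Differential Equations 397 (2024), 316--348.
\bibitem{CM} K. Cheung, R. Mosincat, {\it Stochastic nonlinear Schr\"odinger equations on tori}, Stoch. Partial Differ. Equ. Anal. Comput. 7 (2019), 169--208.
\bibitem{CKSTT04} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\it Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$}, Comm. Pure Appl. Math. 57 (2004), 987--1014.
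\bibitem{CKSTT08} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\it Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, {\it Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024), 399--486.
\bibitem{DLM} B. Dodson, J. L\"uhrmann, D. Mendelson, {\it Almost sure local well-posedness and scattering for the 4D cubic nonlinear Schr\"odinger equation}, Adv. Math. 347 (2019), 619--676.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, {\it Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.
\bibitem{HTT} S. Herr, D. Tataru, N. Tzvetkov, {\it Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. 159 (2011), 329--349.
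\bibitem{IP} A. Ionescu, B. Pausader, {\it The energy-critical defocusing NLS on $\T^3$}, Duke Math. J. 161 (2012), 1581--1612.
\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c san, {\it Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$}, Comm. Partial Differential Equations 44 (2019), 51--71.
\bibitem{KV} R. Killip, M. Vi\c san, {\it Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.
\bibitem{Kwak} B. Kwak, {\it Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.
\bibitem{LT} M. Ledoux, M. Talagrand, {\it Probability in Banach spaces}, Springer, Berlin, 1991.
\bibitem{LOT} G. Li, M. Okamoto, L. Tao, {\it Global well-posedness of the energy-critical stochastic nonlinear Schr\"odinger equation on the three-dimensional torus}, arXiv:2407.15108.
\bibitem{LX} B. Liu, F. Xu, {\it Global well-posedness of the energy-critical nonlinear Schr\"odinger equation on the three-dimensional torus with additive L\'evy noise}, arXiv:2610.19749.
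\bibitem{Luo} Y. Luo, {\it Almost sure local well-posedness for the nonlinear Schr\"odinger equations on $\T^d$ with non-algebraic nonlinearity}, arXiv:2608.04643.
\bibitem{NS} A. Nahmod, G. Staffilani, {\it Almost sure well-posedness for the periodic 3D quintic nonlinear Schr\"odinger equation below the energy space}, J. Eur. Math. Soc. 17 (2015), 1687--1759.
\bibitem{OO} T. Oh, M. Okamoto, {\it On the stochastic nonlinear Schr\"odinger equations at critical regularities}, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020), 869--894.
\bibitem{OP} T. Oh, O. Pocovnicu, {\it A remark on almost sure global well-posedness of the energy-critical defocusing nonlinear wave equations in the periodic setting}, arXiv:1508.00826.
\bibitem{OPW} T. Oh, O. Pocovnicu, Y. Wang, {\it On the stochastic nonlinear Schr\"odinger equations with non-smooth additive noise}, arXiv:1805.08412.
\bibitem{OT} T. Oh, N. Tzvetkov, {\it Quasi-invariant Gaussian measures for the two-dimensional defocusing cubic nonlinear wave equation}, J. Eur. Math. Soc. 22 (2020), 1785--1826.
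\bibitem{Pis} G. Pisier, {\it Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. 5, \'Ecole Polytechnique.
\bibitem{Yue} H. Yue, {\it Almost sure well-posedness for the cubic nonlinear Schr\"odinger equation in the super-critical regime on $\T^d$, $d\ge3$}, arXiv:1808.00657.
\end{thebibliography}
\end{document}
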